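\documentclass[letterpaper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\G}{\mathcal{G}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dn}{\dim_{\mathrm{nuc}}}
\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[Almost Ideals and Nuclear Dimension]{Almost Ideals and the Nuclear Dimension of Uniform Roe Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Winter and Zacharias proved that the nuclear dimension of a uniform Roe algebra is at most the asymptotic dimension of the underlying space, and asked whether the two always agree. We show that the nuclear dimension is at most one whenever the algebra is nuclear. The same bound holds for every nuclear $C^*$-algebra of a twisted principal ample groupoid. The proof splits the algebra into two almost ideals of the kind used in quantitative $K$-theory. We also show that every free amenable action of a countable group on a finite-dimensional compact metrizable space has a crossed product of finite nuclear dimension.
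\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Nuclear dimension was introduced by Winter and Zacharias \cite{WZ} as a noncommutative covering dimension, and its finiteness has become the main regularity hypothesis in the classification of $C^*$-algebras. One of their first examples was the uniform Roe algebra $C^*_u(M)$ of a discrete metric space $M$ of bounded geometry. They proved that $\dn C^*_u(M)\leq\asdim M$, and they asked whether equality holds \cite[Sections 8 and 9]{WZ}. Li and Willett \cite{LW} showed that the two sides vanish together. Li, Liao, and Winter \cite{LLW} obtained equality for a variant of nuclear dimension in which the approximations must respect the diagonal $\ell^\infty(M)$. To our knowledge, the original question has remained open even for $M=\Z^2$, as has the question of whether finite nuclear dimension forces finite asymptotic dimension.

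Our approach has a parallel in quantitative $K$-theory \cite{Yu,OY}, in the form given to it by Chung \cite{Chung}. Its central observation is that once propagation and norms are bounded, an algebra can be cut along subalgebras that behave like ideals only at the given scale. This leads to the controlled Mayer-Vietoris pairs of \cite[Section 5]{Chung} and to the approximate ideal structures of \cite{Wil}. In the motivating example in \cite{Chung}, the two subalgebras come from two subsets of a dynamical system, and the dynamic asymptotic dimension is assumed to be at most one. We show that no dimension hypothesis is needed to obtain two locally finite-dimensional almost ideals, provided that one of them may be conjugated by an almost central unitary of finite propagation (Theorem \ref{decomp}).

As a consequence, the question of Winter and Zacharias has a negative answer, and the nuclear dimension can be computed for every $M$ (Theorem \ref{roe}):
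\[
\dn C^*_u(M)=\begin{cases}0&\text{if }\asdim M=0,\\ 1&\text{if $M$ has property A and }\asdim M>0,\\ \infty&\text{if $M$ does not have property A.}\end{cases}
\]
The upper bound is a special case of Theorem \ref{ample}, which says that a nuclear $C^*$-algebra of a twisted principal ample groupoid has nuclear dimension at most one. The earlier bound for such algebras was the dynamic asymptotic dimension of the groupoid \cite{GWY,BoL}, which may be infinite. Nuclear dimension at most one is known for separable nuclear algebras that are $\mathcal{O}_\infty$-stable \cite{BGSW}, or simple, unital, and $\mathcal{Z}$-stable \cite{CETWW}. Those results do not cover uniform Roe algebras, which contain the compact operators as an ideal.

One further cut shows that $\dn(C(X)\rtimes\Gamma)\leq\dim X+2$ for every free amenable action of a countable group $\Gamma$ on a compact metrizable space $X$ (Theorem \ref{crossed}). If $X$ is finite-dimensional and the action is minimal, the crossed product is therefore classifiable. For amenable groups, this last conclusion also follows from \cite{Kerr,KS} together with the comparison theorem in the recent preprint of Glasner and Liu \cite{GL}. For non-amenable groups, it was proved in \cite{GGKN} for groups with paradoxical towers, under weaker assumptions on the action. Our bound requires neither minimality nor any hypothesis on the group.

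The proof tiles the orbits so that the walls between tiles form a small set. Amenability lets us copy a neighborhood of the walls, in pieces, into the interiors of tiles. These copies serve as extra matrix coordinates, and a rotation in these coordinates carries a function equal to one on the walls close to a function that vanishes there. The rotation is a form of the device used in \cite[Section 2.2]{Chung} to make homotopies Lipschitz, namely adjoining sample points of a path as direct summands and shifting them. It is also related to Berg's technique \cite{Berg}. The copying step is analogous to property (SI) \cite{MS}, and the use of $h$ and $1-h$ as two colors has precedents in \cite{BBSTWW,BW}. On the combinatorial side, we borrow cycle cancellation from the theory of measurable matchings \cite{BKS}, and random partitions in the style of \cite{KT,ET}.

The paper is arranged as follows. Section 2 sets up the groupoids and their filtered algebras. Section 3 constructs tilings with small walls. Section 4 proves the decomposition into two almost ideals, and section 5 derives the results on nuclear dimension. Section 6 explains which part of the definition of a controlled Mayer-Vietoris pair cannot be obtained in this generality.

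\section{Scales, Tilings, and Filtered Groupoid Algebras}

This section collects the terminology used in the rest of the paper. A locally compact Hausdorff \'etale groupoid is \emph{ample} if its unit space is totally disconnected, and \emph{principal} if its isotropy groups are trivial. Until the end of section 4, $\G$ is a principal ample groupoid with compact unit space $X$. We make no countability assumption. We regard $\G$ as an equivalence relation on $X$ carrying its own topology, and write $(x,y)$ for the arrow from $y$ to $x$.

\subsection{Scales and tilings}

\begin{defn}\leavevmode
\begin{enumerate}
\item A \emph{scale} is a compact open set $K\subset\G$ with $X\subset K=K^{-1}$. We put
\[K(x)=\{y:(x,y)\in K\},\quad K(Z)=\bigcup_{x\in Z}K(x),\quad \deg K=\max_x|K(x)|.\]
A set $Y\subset X$ is \emph{$K$-separated} if $K(y)\cap Y=\{y\}$ for all $y\in Y$.
\item A \emph{tiling} is a scale $\PP$ that is an equivalence relation. Its classes are called \emph{tiles}, and its \emph{$K$-boundary} is the clopen set
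\[\partial_K\PP=\{x\in X:K(x)\not\subset\PP(x)\}.\]
\item A map $\theta:Z\to X$ on a clopen set $Z$ is \emph{controlled} if $\{(\theta(x),x):x\in Z\}$ is a compact open subset of $\G$.
\end{enumerate}
\end{defn}

Every compact subset of $\G$ lies in a scale, and every scale has finite degree. In particular, the fibers of a controlled map have bounded cardinality. Enlarging a tiling can only shrink its $K$-boundary.

\begin{lem}\label{color}
For every scale $K$, there is a finite partition of $X$ into $K$-separated clopen sets.
\end{lem}

\begin{proof}
The image of the compact set $K\setminus X$ in $X\times X$ misses the diagonal, so any sufficiently fine clopen partition will do.
\end{proof}

\begin{rem}\label{local}
Each point has a clopen neighborhood $V$ such that the arrows of $K$ with source in $V$ form a disjoint union of compact open bisections with source $V$. Consequently the finite set $K(x)$, together with the values on it of finitely many locally constant functions on $X$ or $\G$, is locally constant in $x$ up to isomorphism. Anything computed from such data is again locally constant.

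When such a computation involves a choice among nearby points, we number the sets given by Lemma \ref{color} for a sufficiently large scale, call these numbers \emph{colors}, and take the \emph{first} option in the resulting order. For example, the first points of the tiles of a tiling form a clopen set of representatives. All the combinatorial constructions below consist of finitely many steps of this kind, so the sets they produce are clopen and the maps they produce are controlled.
\end{rem}

\begin{defn}
The groupoid $\G$ is \emph{amenable} if for every scale $K$ and every $\eta>0$ there is a non-negative $\xi\in C_c(\G)$ such that
\[\sum_z\xi(x,z)=1\quad(x\in X),\qquad \sum_z|\xi(x,z)-\xi(y,z)|<\eta\quad((x,y)\in K).\]
We call $\xi$ a \emph{$(K,\eta)$-kernel} if it is moreover locally constant with values in $\frac1N\Z$ for some positive integer $N$.
\end{defn}

If $\G$ is amenable, then $(K,\eta)$-kernels exist for all $K$ and $\eta$: approximate $\xi$ from below by a locally constant function with rational values, and put the missing mass on the unit space. To a $(K,\eta)$-kernel we attach the sets
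\[I_x=\{(z,i):1\leq i\leq N\xi(x,z)\}\subset X\times\{1,\ldots,N\}.\]
They satisfy $|I_x|=N$, and $|I_x\mathbin{\triangle}I_y|<\eta N$ for $(x,y)\in K$.

\subsection{Filtered groupoid algebras and nuclear dimension}

Let $\Sigma$ be a twist over $\G$ \cite{Kum}, and let $A=C^*_r(\G,\Sigma)$ be the reduced completion of the compactly supported continuous sections of the associated line bundle. For a compact open set $K\subset\G$, let $A_K$ be the space of sections supported in $K$. Then $A_KA_L\subset A_{KL}$, $A_X=C(X)$, and $\bigcup_KA_K$ is dense in $A$. Thus $A$ is filtered as in \cite{Chung}, with scales in place of real numbers, and we say that elements of $\bigcup_KA_K$ have \emph{finite propagation}.

The twist is trivial over each orbit $O$. After trivializing it, we get a representation of $A$ on $\ell^2(O)$ in which $C(X)$ acts by multiplication and the matrix of $a\in A_K$ vanishes off $K$. The norm of $A$ is the supremum of the norms in these representations. For $f\in C(X)$, put
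\[\var_Kf=\sup_{(x,y)\in K}|f(x)-f(y)|.\]
If $K$ is a scale and $a\in A_K$ is a contraction, the Schur test gives
\begin{equation}\label{schur}
\|[a,f]\|\leq\deg K\cdot\var_Kf.
\end{equation}

Line bundles over compact totally disconnected spaces are trivial. Hence every compact open bisection supports a section of modulus one, which is a partial isometry in $A$ implementing that bisection. If $\PP$ is a tiling, such partial isometries provide matrix units that identify $A_\PP$ with a finite direct sum of algebras $M_j(C(V))$, where the sets $V$ are clopen. In particular, $A_\PP$ is \emph{locally finite-dimensional}: each finite subset can be approximated arbitrarily well from a finite-dimensional $C^*$-subalgebra.

We abbreviate ``completely positive contractive'' to c.p.c. Such a map has \emph{order zero} if it preserves orthogonality of positive elements.

\begin{defn}\cite{WZ}
A $C^*$-algebra $B$ satisfies $\dn B\leq d$ if, for every finite set $F\subset B$ and every $\varepsilon>0$, there are finite-dimensional $C^*$-algebras $D_0,\ldots,D_d$, c.p.c.\ maps $\psi_j:B\to D_j$, and c.p.c.\ order zero maps $\phi_j:D_j\to B$ such that $\|a-\sum_j\phi_j\psi_j(a)\|<\varepsilon$ for all $a\in F$.
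\end{defn}

\section{Controlled Cutting}

From now until the end of section 4, we assume that $\G$ is amenable. Here we construct tilings whose boundaries are small in a fractional sense, and then convert fractional smallness into actual injections.

\subsection{Transports}

\begin{defn}
A \emph{transport} is a locally constant, compactly supported function $\mu:\G\to[0,\infty)$. Its \emph{row sum} at $x$ is $\sum_y\mu(x,y)$, and its \emph{column sum} at $y$ is $\sum_x\mu(x,y)$. For locally constant functions $f,g:X\to[0,\infty)$, we write $f\preceq g$ if some transport has row sums equal to $f$ and column sums at most $g$.
\end{defn}

The relation $\preceq$ is preserved when both sides are multiplied by a positive constant.

\begin{lem}\label{order}
The relation $\preceq$ is transitive. If $\sum_{x\in T}f(x)\leq\sum_{x\in T}g(x)$ for every tile $T$ of some tiling, then $f\preceq g$. In particular, $f\leq g$ implies $f\preceq g$.
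\end{lem}

\begin{proof}
We use the convention $0/0=0$. If $\mu$ witnesses $f\preceq g$ and $\mu'$ witnesses $g\preceq g'$, then $(x,z)\mapsto\sum_y\mu(x,y)\mu'(y,z)/g(y)$ witnesses $f\preceq g'$. For the second statement, take $\mu(x,y)=f(x)g(y)/\sum_{z\in T}g(z)$ for $x,y$ in the same tile $T$.
\end{proof}

\subsection{Tilings with small boundary}

\begin{prop}\label{cut}
Let $\PP_0$ be a tiling, $K$ a scale, $\Y$ a finite family of clopen subsets of $X$, and $0<\delta\leq\frac12$. There is a tiling $\PP\supset\PP_0$ such that, for every $Y\in\Y$,
\[1_{Y\cap\partial_K\PP}\preceq\delta1_Y\qquad\text{and}\qquad 1_Y\preceq2\cdot1_{Y\setminus\partial_K\PP}.\]
\end{prop}

\begin{proof}
Both conclusions persist when $\PP$ is enlarged. We may therefore treat the members of $\Y$ one after another, and assume that $\Y=\{Y\}$.

Put $\eta=\delta/(2\deg K)$. Take a $(\PP_0K\PP_0,\eta)$-kernel $\xi$, and replace $\xi(x,z)$ by $\xi(\bar x,z)$, where $\bar x$ is the first point of $\PP_0(x)$. This gives a $(K,\eta)$-kernel for which $I_x$ depends only on $\PP_0(x)$. Set
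\[I_y^+=\bigcup_{x\in K(y)}I_x,\qquad I_y^-=\bigcap_{x\in K(y)}I_x.\]
Then $|I_y^+\setminus I_y^-|\leq\sum_{x\in K(y)}|I_x\mathbin{\triangle}I_y|\leq\delta N/2$, and $N\leq|I_y^+|\leq2N$.

Consider a labeling $\lambda:X\times\{1,\ldots,N\}\to\{1,\ldots,Q\}$. Declare $x$ and $x'$ equivalent if $(x,x')\in\PP_0$, or if $\lambda$ has a unique minimizer on each of $I_x$ and $I_{x'}$ and these minimizers coincide. This is an equivalence relation $\PP$ containing $\PP_0$, and it is a tiling when $\lambda$ is locally constant. Call $y$ \emph{good} if $\lambda$ has a unique minimizer on $I_y^+$ and it lies in $I_y^-$, and call $y$ \emph{bad} otherwise. Good points do not lie in $\partial_K\PP$. For independent uniform labels, the probability that $y$ is bad is at most $\delta/2+(2N)^2/Q$. Fix $Q$ so that this is at most $\delta$.

We now choose a locally constant labeling by the method of conditional expectations. Let $L$ be a scale with $I_y^+\subset L(y)\times\{1,\ldots,N\}$ for all $y$, and partition $X$ into $L^2$-separated clopen sets $X_1,\ldots,X_m$. At stage $j$ we fix $\lambda(z,\cdot)$ for all $z\in X_j$. For $y\in Y$, let $p_j(y)$ be the probability that $y$ is bad, given the labels fixed in the first $j$ stages. Put $p_j=0$ off $Y$. Then $p_0\leq\delta1_Y$.

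The sets $L(z)$ with $z\in X_j$ are pairwise disjoint, and $p_j=p_{j-1}$ outside their union. For $y\in L(z)$, the only new labels that affect $p_j(y)$ are those in $\lambda(z,\cdot)$, and averaging over them gives $p_{j-1}(y)$. We can therefore take for $\lambda(z,\cdot)$ the lexicographically first choice such that
\[\sum_{y\in L(z)}p_j(y)\leq\sum_{y\in L(z)}p_{j-1}(y).\]
By Remark \ref{local}, the labels and the function $p_j$ are locally constant. Apply Lemma \ref{order} to the tiling consisting of these sets $L(z)$ and the remaining singletons. We obtain $p_j\preceq p_{j-1}$ and $1_Y-p_{j-1}\preceq1_Y-p_j$. Since $p_m$ is the indicator function of the bad points of $Y$,
\begin{gather*}
1_{Y\cap\partial_K\PP}\leq p_m\preceq p_0\leq\delta1_Y,\\
\tfrac121_Y\leq1_Y-p_0\preceq1_Y-p_m\leq1_{Y\setminus\partial_K\PP}.\qedhere
\end{gather*}
\end{proof}

\subsection{Rounding and comparison}

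The important feature of the next lemma is that the error does not depend on the support of the transport.

\begin{lem}\label{round}
For every transport $\mu$, there is an integer-valued transport $\mu'$, vanishing wherever $\mu$ does, such that for all $x,y\in X$,
\[\sum_z\mu'(x,z)\geq\sum_z\mu(x,z)-2,\qquad\sum_z\mu'(z,y)\leq\sum_z\mu(z,y)+2.\]
\end{lem}

\begin{proof}
Form the bipartite graph on $X\times\{0,1\}$ that has an edge of weight $\mu(x,y)$ between $(x,0)$ and $(y,1)$ whenever $\mu(x,y)>0$. Choose a scale $K$ supporting $\mu$, and a $(K,\frac12)$-kernel. The sets $U_\iota=\{x:\iota\in I_x\}$ have cardinality bounded by some $m$.

We first destroy all cycles of length at most $2m$ without changing any row or column sum. Color $X$ by $K^{2m}$-separated clopen sets, and define the type of such a cycle by replacing each of its vertices with its color and its side. There are finitely many types. Two cycles of the same type that share a vertex are equal, since all their points are $K^{2m}$-related. Go through the types in turn. On each cycle of the current type that is still present, divide the edges into the two alternating classes. Subtract the least weight occurring in the first class from every edge of that class, and add it to every edge of the second class. This deletes an edge of the cycle, creates no edge, and preserves the total weight at each vertex.

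In the resulting graph, each set $U_\iota\times\{0,1\}$ spans a forest. Orient each tree of this forest toward its first vertex, so that every vertex has at most one outgoing edge in the forest. An edge between $(x,0)$ and $(y,1)$ belongs to $|I_x\cap I_y|>3N/4$ of the forests, so it receives one of its two orientations more than $N/3$ times. Give it such an orientation. Each vertex belongs to exactly $N$ forests, and therefore now has at most two outgoing edges.

Round the weight down on edges directed away from $X\times\{0\}$, and up on edges directed away from $X\times\{1\}$. Only an outgoing edge can decrease a row sum or increase a column sum, and it does so by less than one.
\end{proof}

\begin{prop}\label{compare}
Let $S,T\subset X$ be clopen, and let $n\geq1$ be an integer. If $(n+2)1_S\preceq\frac121_T$, then there are controlled injections $\beta_1,\ldots,\beta_n:S\to T$ with pairwise disjoint images.
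\end{prop}

\begin{proof}
Let $\mu$ witness the hypothesis. For $x\in S$, the set $T_x=\{y:\mu(x,y)>0\}$ is contained in $T$. It has at least four points, because $\mu\leq\frac12$. Choosing greedily, one color at a time, we find a clopen set $S_0\subset S$ that is maximal subject to the sets $T_x$, $x\in S_0$, being pairwise disjoint. Every $T_x$ meets $T_{x_0}$ for some $x_0\in S_0$. Hence there is a controlled map
\[q:\bigcup_{x\in S}T_x\to S_0\]
that takes the value $x_0$ on $T_{x_0}$ for each $x_0\in S_0$. All its fibers have at least four points.

The transport $\nu(x,x_0)=\sum_{q(y)=x_0}\mu(x,y)$ has row sums $n+2$ on $S$, and column sum at most $\frac12|q^{-1}(x_0)|$ at $x_0\in S_0$. Lemma \ref{round} gives an integer-valued transport $\nu'$ whose row sums are at least $n$ on $S$, and whose column sum at $x_0$ is at most
\[\tfrac12|q^{-1}(x_0)|+2\leq|q^{-1}(x_0)|.\]
Distribute the points of each fiber $q^{-1}(x_0)$ in order of color, giving $\nu'(x,x_0)$ of them to each $x$. No point is given out twice, and each $x\in S$ receives at least $n$ points. Let $\beta_i(x)$ be the $i$th of them.
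\end{proof}

\section{A Decomposition into Two Almost Ideals}

We now pass from the groupoid to its algebra. After two preliminary lemmas, we prove the decomposition on which all our results rest.

\subsection{Almost central copies}

The following lemma moves a possibly unbounded part of an orbit by moving bounded pieces of it independently. The resulting partial isometry almost commutes with a prescribed finite set, however far the pieces travel.

\begin{lem}\label{copy}
Let $K$ be a scale, $F\subset A_K$ a finite set of contractions, and $\eta>0$. There are a scale $L$ and a finite clopen partition $\Y$ of $X$ with the following property.

Let $Z\subset X$ be clopen, put $Z'=L(K(Z))$, and let $\theta:Z'\to X$ be a controlled map such that
\begin{itemize}
\item $\theta(Z'\cap Y)\subset Y$ for every $Y\in\Y$;
\item the sets $L(\theta(y))$, $y\in Z'$, are pairwise disjoint.
\end{itemize}
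Then there is a partial isometry $v\in A$ of finite propagation such that
\[v^*v=1_{K(Z)},\qquad vv^*\leq1_{L(\theta(Z'))},\qquad\|(av-va)1_Z\|\leq\eta\quad(a\in F).\]
\end{lem}

\begin{proof}
Put $\kappa=\deg K$ and $\eta_0=\eta/(1+\kappa)$. Choose a $(K,\eta_0^2)$-kernel $\xi$, supported in a scale $L_0$, and let $L=KL_0K$. The function $\rho_y(x)=\xi(x,y)^{1/2}$ is supported in $L_0(y)$. We have $\sum_y\rho_y^2=1$, and
\begin{equation}\label{rho}
\sum_y|\rho_y(x)-\rho_y(x')|^2\leq\eta_0^2\qquad((x,x')\in K).
\end{equation}

Partition $X$ into $LKL$-separated clopen sets $Y$ such that the arrows of $L$ with source in $Y$ form a disjoint union of compact open bisections with source $Y$, each contained in or disjoint from $L_0$. For each $Y$, choose partial isometries $w_j$ implementing these bisections. They have orthogonal ranges, and for $y\in Y$ the vectors $w_j\delta_y$ form an orthonormal basis of $\ell^2(L(y))$. Since $Y$ is $LKL$-separated, $w_i^*aw_j$ is a continuous function on $Y$ for each $a\in F$. Refine the partition, restricting the $w_j$ accordingly, until all these functions oscillate by at most $\eta_0/\deg L$ on each member. This defines $\Y$.

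Now let $Z$ and $\theta$ be given. The map $\theta$ is injective, so there is a partial isometry $t_Y$ implementing its restriction to $Z'\cap Y$. Put $T_Y=\sum_jw_jt_Yw_j^*$. For $y\in Z'\cap Y$, this operator restricts to a unitary
\[T_y:\ell^2(L(y))\to\ell^2(L(\theta(y))),\qquad w_j\delta_y\mapsto c_yw_j\delta_{\theta(y)},\]
where $|c_y|=1$ and $c_y$ does not depend on $j$. It carries $\ell^2(L_0(y))$ onto $\ell^2(L_0(\theta(y)))$. In these bases, the compressions of $a\in F$ to $\ell^2(L(y))$ and $\ell^2(L(\theta(y)))$ differ in norm by at most $\eta_0$. Also, $a$ maps $\ell^2(L_0(z))$ into $\ell^2(L(z))$ for every $z$. Hence
\begin{equation}\label{pattern}
\|(aT_y-T_ya)\zeta\|\leq\eta_0\|\zeta\|\qquad(\zeta\in\ell^2(L_0(y))).
\end{equation}

The function $\rho_Y=\sum_{y\in Y}\rho_y$ is locally constant, so $v=\sum_{Y\in\Y}T_Y\rho_Y1_{K(Z)}$ is an element of $A$ of finite propagation. On each orbit it acts as
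\[v=\sum_{y\in Z'}T_y\rho_y1_{K(Z)}.\]
The summands have orthogonal ranges, and $\rho_y1_{K(Z)}=0$ for $y\notin Z'$. This proves the assertions about $v^*v$ and $vv^*$.

Finally, let $\zeta$ be a unit vector supported in the intersection of $Z$ with an orbit. Then $a\zeta$ is supported in $K(Z)$, so
\[(av-va)\zeta=\sum_{y\in Z'}(aT_y-T_ya)\rho_y\zeta+\sum_{y\in Z'}T_y[a,\rho_y]\zeta.\]
In each sum the $y$th term lies in $\ell^2(L(\theta(y)))$, so the terms are orthogonal. The first sum has norm at most $\eta_0$ by \eqref{pattern}. By the Cauchy-Schwarz inequality and \eqref{rho}, the square of the norm of the second is at most
\[\kappa\sum_{(x,x')\in K}|\zeta(x')|^2\sum_y|\rho_y(x)-\rho_y(x')|^2\leq\kappa^2\eta_0^2.\]
Thus $\|(av-va)\zeta\|\leq(1+\kappa)\eta_0=\eta$.
\end{proof}

\subsection{A Lipschitz path of rotations}

For an integer $n\geq1$ and $t\in[0,1]$, let
\[\Delta(t)=\diag\bigl(t,\tfrac1n,\tfrac2n,\ldots,\tfrac nn\bigr)\in M_{n+1}(\mathbb{C}).\]

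\begin{lem}\label{ladder}
There is a $\frac{\pi n}{2}$-Lipschitz path of unitaries $W:[0,1]\to M_{n+1}(\mathbb{C})$ such that $\|W(t)\Delta(t)W(t)^*-\Delta(0)\|\leq\frac2n$ for all $t$.
\end{lem}

\begin{proof}
Denote the standard basis by $e_0,\ldots,e_n$, and let $R_j(s)$ be the rotation through the angle $\pi s/2$ from $e_0$ toward $e_j$. For $\frac{j-1}{n}\leq t\leq\frac jn$, put
\[W(t)=R_1(1)\cdots R_{j-1}(1)R_j(nt-j+1).\]
Then $W(\frac jn)$ sends $e_0$ to $e_j$, sends $e_i$ to $-e_{i-1}$ for $1\leq i\leq j$, and fixes the other basis vectors. Hence $W(\frac jn)\Delta(\frac jn)W(\frac jn)^*$ is within $\frac1n$ of $\Delta(0)$. Since $R_j(s)$ commutes with $\Delta(\frac jn)$, this matrix equals $W(t)\Delta(\frac jn)W(t)^*$ for all $t$ in the above interval. Replacing $\Delta(\frac jn)$ by $\Delta(t)$ costs at most another $\frac1n$.
\end{proof}

\subsection{The decomposition}

\begin{thm}\label{decomp}
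Let $\G$ be an amenable principal ample groupoid with compact unit space $X$, and let $A=C^*_r(\G,\Sigma)$ for a twist $\Sigma$. Let $K$ be a scale, $F\subset A_K$ a finite set of contractions, and $\varepsilon>0$. Then there are a tiling $\PP$, a locally constant function $h:X\to[0,1]$ with $\var_Kh\leq\varepsilon$, and a unitary $u\in A$ of finite propagation such that, for all $a\in F$,
\[\|[u,a]\|\leq\varepsilon,\qquad ha\in A_\PP,\qquad\dist\bigl((1-h)a,\,u^*A_\PP u\bigr)\leq2\varepsilon.\]
\end{thm}

\begin{proof}
We may assume that $F=F^*$. Put $\kappa=\deg K$. Choose an integer $n\geq4/\varepsilon$, then $\eta>0$ with
\[(n+1)^2(4+5n\kappa)\eta\leq\varepsilon,\]
and then an integer $R\geq1/\eta$. Let $L$ and $\Y$ be given by Lemma \ref{copy} for $K$, $F$, and $\eta$.

For any tiling $\PP$, define
\[g_\PP(x)=\frac1R\bigl|\{1\leq j\leq R:K^j(x)\subset\PP(x)\}\bigr|.\]
This function vanishes on $\partial_K\PP$ and equals one precisely off $\partial_{K^R}\PP$. If $(x,y)\in K$ and $K^j(x)\subset\PP(x)$ with $j\geq1$, then $K^{j-1}(y)\subset\PP(y)$. Hence $\var_Kg_\PP\leq\eta$. Note also that
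\begin{equation}\label{inside}
fA_K\subset A_\PP\quad\text{whenever $f\in C(X)$ vanishes on }\partial_K\PP.
\end{equation}

\emph{Step 1: Tiles to receive the copies.} Choose a scale $L_1$ with $K^{R+1}(L(y))\subset L_1(y)$ for all $y$. By Proposition \ref{cut}, there is a tiling $\PP_0$ with
\[1_Y\preceq2\cdot1_{Y\setminus\partial_{L_1}\PP_0}\qquad(Y\in\Y).\]
Call the points outside $\partial_{L_1}\PP_0$ \emph{deep}. If $y$ is deep, then $L(y)\subset\PP_0(y)$ and $g_{\PP_0}=1$ on $L(y)$.

Define the \emph{type} of a tile of $\PP_0$ to be the set $\tau\subset\Y$ of those $Y$ that contain a deep point of the tile. Let $B_\tau$ be the set of first points of the tiles of type $\tau$. The transports above allow us to assign to each $y\in Y$ a deep point of $Y$ in a controlled way. Passing to the first point of its tile gives a controlled map $\varphi:X\to\bigcup_\tau B_\tau$. The clopen sets $X_\tau=\varphi^{-1}(B_\tau)$ partition $X$, and
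\begin{equation}\label{type}
Y\cap X_\tau\neq\emptyset\quad\Longrightarrow\quad Y\in\tau.
\end{equation}
If $c\geq1$ bounds the cardinality of the fibers of $\varphi$, then $1_{X_\tau}\preceq c1_{B_\tau}$.

\emph{Step 2: A much smaller boundary.} Apply Proposition \ref{cut} again, with the family $\{X_\tau\}$ and $\delta=1/(2c(n+2))$. We get a tiling $\PP\supset\PP_0$ such that
\[(n+2)1_{X_\tau\cap\partial_{L_1}\PP}\preceq\tfrac121_{B_\tau}\quad\text{for every }\tau.\]
Put $Z=\partial_{K^R}\PP$ and $Z'=L(K(Z))$. If $x\in Z$ and $y\in L(K(x))$, then $L_1(y)$ contains $K^R(x)$, which meets two tiles of $\PP$. Hence $Z'\subset\partial_{L_1}\PP$.

Applying Proposition \ref{compare} for each $\tau$, we obtain controlled injections $\beta_1,\ldots,\beta_n$ on $Z'$ that have disjoint images and satisfy $\beta_i(Z'\cap X_\tau)\subset B_\tau$. By \eqref{type}, the tile $\PP_0(\beta_i(y))$ has a deep point in the member of $\Y$ containing $y$. Let $\theta_i(y)$ be the first such point.

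For distinct pairs $(i,y)$, the sets $L(\theta_i(y))$ lie in distinct tiles of $\PP_0$. They also miss $Z$, because $g_{\PP_0}=1$ on them and $Z\subset\partial_{K^R}\PP_0$. Thus $Z$ and the sets $Z_i=L(\theta_i(Z'))$, $1\leq i\leq n$, are pairwise disjoint. Lemma \ref{copy} gives partial isometries $v_1,\ldots,v_n$ with
\[v_i^*v_i=1_{K(Z)},\qquad v_iv_i^*\leq1_{Z_i},\qquad\|(av_i-v_ia)1_Z\|\leq\eta\quad(a\in F).\]
We also put $v_0=1$.

\emph{Step 3: The function $h$.} Let $h=(1-\frac in)g_{\PP_0}$ on the tiles of $\PP_0$ that meet $\beta_i(Z')$, for $1\leq i\leq n$, and let $h=0$ on all other tiles. If two $K$-related points lie in different tiles of $\PP_0$, then $h$ vanishes at both. Therefore $\var_Kh\leq\eta\leq\varepsilon$. Since $h$ vanishes on $\partial_K\PP_0\supset\partial_K\PP$, we have $hF\subset A_\PP$ by \eqref{inside}.

Put $k=1-h$ and $k'=g_\PP k$. Then $\var_Kk'\leq2\eta$ and $k'F\subset A_\PP$. The functions $k$ and $k'$ agree off $Z$, and both equal $\frac in$ on $Z_i$.

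\emph{Step 4: The unitary $u$.} The partial isometries $s_i=v_i1_Z$, $0\leq i\leq n$, have initial projection $1_Z$ and orthogonal ranges. They define a $*$-homomorphism
\[\pi:M_{n+1}(C(Z))\to A,\qquad\pi(b)=\sum_{i,j}s_ib_{ij}s_j^*.\]
Let $p=\pi(1)$, so that $1_Z\leq p$. By Step 3, both $k$ and $k'$ commute with $p$, and
\[kp=\pi(\Delta\circ k|_Z),\qquad k'p=\pi(\Delta\circ k'|_Z),\qquad k(1-p)=k'(1-p).\]
With $W$ as in Lemma \ref{ladder}, define
\[U(x)=W(k'(x))^*W(k(x))\quad(x\in X),\qquad u=\pi(U|_Z)+1-p.\]
Then $u$ is a unitary of finite propagation, and
\begin{equation}\label{conj}
\|uku^*-k'\|\leq\sup_{x\in X}\|U(x)\Delta(k(x))U(x)^*-\Delta(k'(x))\|\leq\frac4n\leq\varepsilon.
\end{equation}

The functions $f_{ij}=U_{ij}-\delta_{ij}$ on $X$ vanish off $Z$. They satisfy $\|f_{ij}\|\leq2$ and $\var_Kf_{ij}\leq\frac{\pi n}{2}\cdot3\eta\leq5n\eta$. Moreover, $u=1+\sum_{i,j}v_if_{ij}v_j^*$. For $a\in F$,
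\begin{align*}
[a,v_if_{ij}v_j^*]&=(av_i-v_ia)1_Zf_{ij}v_j^*+v_i[a,f_{ij}]v_j^*\\
&\qquad+v_if_{ij}\bigl((v_ja^*-a^*v_j)1_Z\bigr)^*.
\end{align*}
By Step 2 and \eqref{schur}, the three terms have norms at most $2\eta$, $5n\kappa\eta$, and $2\eta$. Summing over $i$ and $j$ gives $\|[a,u]\|\leq\varepsilon$. Together with \eqref{conj}, this yields
\[\|ka-u^*(k'a)u\|\leq\|k-u^*k'u\|+\|[u,a]\|\leq2\varepsilon.\]
Since $k'a\in A_\PP$, the proof is complete.
\end{proof}

\section{Nuclear Dimension}

We apply Theorem \ref{decomp} first to ample groupoids and uniform Roe algebras, and then to actions on spaces of positive dimension.

\subsection{Principal ample groupoids}

\begin{lem}\label{twocolor}
Let $A$ be as in Theorem \ref{decomp}. For every finite set $F\subset A$ and every $\gamma>0$, there are finite-dimensional $C^*$-subalgebras $D_0,D_1\subset A$ and c.p.c.\ maps $\psi_j:A\to D_j$ such that $\|a-\psi_0(a)-\psi_1(a)\|<\gamma$ for all $a\in F$.
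\end{lem}

\begin{proof}
By density and rescaling, we may assume that $F$ consists of contractions in $A_K$ for a scale $K$. Apply Theorem \ref{decomp} with some $\varepsilon>0$, and put $h_0=h$ and $h_1=1-h$. Since $A_\PP$ is locally finite-dimensional, there are finite-dimensional $C^*$-subalgebras $D_0\subset A_\PP$ and $D_1\subset u^*A_\PP u$ with $\dist(h_ja,D_j)\leq3\varepsilon$ for $a\in F$.

By Arveson's extension theorem, the identity of $D_j$ extends to a c.p.c.\ map $E_j:A\to D_j$. Put $\psi_j(a)=E_j(h_j^{1/2}ah_j^{1/2})$. Since $\var_Kh_j^{1/2}\leq\sqrt\varepsilon$, the estimate \eqref{schur} gives
\[\|\psi_j(a)-h_ja\|\leq\deg K\cdot\sqrt\varepsilon+6\varepsilon\qquad(a\in F).\]
The scale $K$ was fixed before $\varepsilon$, so we can make this less than $\gamma/2$.
\end{proof}

\begin{thm}\label{ample}
Let $\Sigma$ be a twist over a principal ample groupoid $\G$. If $C^*_r(\G,\Sigma)$ is nuclear, then $\dn C^*_r(\G,\Sigma)\leq1$.
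\end{thm}

\begin{proof}
The reduced $C^*$-algebra of a twisted Hausdorff \'etale groupoid is nuclear if and only if the groupoid is amenable \cite{Tak}. If the unit space is compact, the result thus follows from Lemma \ref{twocolor}, with the inclusions of $D_0$ and $D_1$ as the order zero maps. In general, the algebra is the closure of the directed union of its corners defined by compact open subsets of the unit space. Each corner is nuclear and is the algebra of the restricted groupoid, so it has nuclear dimension at most one. Composing its approximations with the compression onto the corner proves the result.
\end{proof}

\begin{cor}
A separable nuclear $C^*$-algebra that has a $C^*$-diagonal with totally disconnected spectrum has nuclear dimension at most one.
\end{cor}

\begin{proof}
By Kumjian's theorem \cite{Kum}, the algebra is that of a twisted principal \'etale groupoid whose unit space is the spectrum of the diagonal.
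\end{proof}

\subsection{Uniform Roe algebras}

A discrete metric space $M$ has \emph{bounded geometry} if the balls of each given radius have bounded cardinality. Its uniform Roe algebra $C^*_u(M)$ is the norm closure of the operators of finite propagation on $\ell^2(M)$.

\begin{thm}\label{roe}
Let $M$ be a discrete metric space of bounded geometry. Then $\dn C^*_u(M)$ is zero if $\asdim M=0$, one if $M$ has property A and $\asdim M>0$, and infinite if $M$ does not have property A.
\end{thm}

\begin{proof}
The algebra $C^*_u(M)$ is the reduced $C^*$-algebra of the coarse groupoid of $M$, which is a principal Hausdorff \'etale groupoid with unit space $\beta M$. It is nuclear if and only if $M$ has property A. For these facts, see \cite{STY} and \cite[Chapter 10]{Roe}. Since $\beta M$ is totally disconnected, Theorem \ref{ample} gives $\dn C^*_u(M)\leq1$ when $M$ has property A. A non-nuclear algebra has infinite nuclear dimension. Finally, $\dn C^*_u(M)=0$ if and only if $\asdim M=0$, by \cite{WZ,LW}.
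\end{proof}

\begin{ex}
The uniform Roe algebra of every infinite, finitely generated, exact group has nuclear dimension one. This includes $\Z^d$, whose asymptotic dimension is $d$, and $\Z\wr\Z$, whose asymptotic dimension is infinite.
\end{ex}

\subsection{Actions on finite-dimensional spaces}

Let a countable group $\Gamma$ act freely on a compact metrizable space $X$, which need no longer be totally disconnected. Call a closed set $E\subset X$ \emph{thin} if $\sup_x|E\cap\Gamma x|<\infty$. Translates, closed subsets, and finite unions of thin sets are thin. Szab\'o proved that if $\dim X<\infty$, then the open sets with thin boundary form a base for the topology of $X$ \cite[Theorem 3.8]{Sz}. (For finite $\Gamma$ this is trivial.)

\begin{lem}\label{thin}
Let $E\subset X$ be thin, let $S\subset\Gamma$ be a finite symmetric set containing the identity, and let $R\geq1$ be an integer. There are a continuous function $f:X\to[0,1]$ and a $C^*$-subalgebra $B\subset C(X)\rtimes_r\Gamma$ such that
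\begin{itemize}
\item $f=1$ on $E$, and $|f(sx)-f(x)|\leq1/R$ for all $s\in S$ and $x\in X$;
\item $f^{1/2}af^{1/2}\in B$ for every $a\in C_c(\Gamma,C(X))$ supported in $S$;
\item $\dn B\leq\dim X$.
\end{itemize}
\end{lem}

\begin{proof}
The closed set $S^RE$ meets each orbit in at most $b$ points, for some $b$. By freeness, $\bigcap_{g\in D}g^{-1}S^RE=\emptyset$ for every $D\subset S^b$ with $|D|=b+1$. By compactness, the same holds with some open neighborhood $V$ of $S^RE$ in place of $S^RE$. In the graph on $V$ with edges $\{x,sx\}$, $s\in S$, every component therefore has at most $b$ points.

Choose a continuous function $f_0:X\to[0,1]$ that equals one on $E$ and is supported in $\bigcap_{g\in S^R}g^{-1}V$. Then
\[f(x)=\max_{0\leq j\leq R}\ \max_{g\in S^j}\ \Bigl(1-\frac jR\Bigr)f_0(gx)\]
has the first property and is supported in $V$. Let $B$ be the $C^*$-algebra of the open subgroupoid with unit space $V$ generated by the edges above. The second property is then immediate.

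This subgroupoid is principal with orbits of size at most $b$, so $B$ is subhomogeneous. Its space of $j$-dimensional irreducible representations is the space of orbits of size $j$. That space is locally homeomorphic to a locally closed subset of $X$, so its dimension is at most $\dim X$. By \cite{Win04}, the decomposition rank of a separable subhomogeneous algebra is the largest of these dimensions, and decomposition rank bounds nuclear dimension. (This last step also appears in \cite[Section 8]{GWY}.)
\end{proof}

\begin{thm}\label{crossed}
Let a countable group $\Gamma$ act freely and amenably on a compact metrizable space $X$. Then
\[\dn(C(X)\rtimes_r\Gamma)\leq\dim X+2.\]
\end{thm}

\begin{proof}
We may assume that $d=\dim X$ is finite. The subsets of $X$ with thin boundary form a $\Gamma$-invariant Boolean algebra. Call a linear combination of their indicator functions a \emph{step function}. The closure of the step functions in $\ell^\infty(X)$ is $C(\tilde X)$ for a compact totally disconnected $\Gamma$-space $\tilde X$. It contains $C(X)$ by Szab\'o's theorem. Thus $\tilde X$ is an extension of $X$, and the action on it is free and amenable. Write
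\[A=C(X)\rtimes_r\Gamma\subset\tilde A=C(\tilde X)\rtimes_r\Gamma.\]

Fix a finite set $F\subset C_c(\Gamma,C(X))$ and $\varepsilon>0$. Lemma \ref{twocolor} gives finite-dimensional subalgebras $D_0,D_1\subset\tilde A$ and c.p.c.\ maps $\psi_j:A\to D_j$ with $\|a-\psi_0(a)-\psi_1(a)\|<\varepsilon$ on $F$.

Approximate the elements of bases of $D_0$ and $D_1$ by sequences in the algebraic crossed product whose coefficients are step functions. Only countably many step functions occur, so there is an increasing sequence of thin sets $E_m$ such that each of these functions is locally constant off some $E_m$. Let $S_m$ be finite symmetric sets that increase to $\Gamma$ and contain the identity and the supports of the elements of $F$. Let $f_m$ and $B_m$ be given by Lemma \ref{thin} for $E_m$, $S_m$, and $R=m$.

The sequence $(f_m)$ is asymptotically central in $\tilde A$. The product of $1-f_m$ with any one of our step functions is continuous for large $m$, so $\dist((1-f_m)c,A)\to0$ for $c\in D_j$. Consequently $c\mapsto((1-f_m)c)_m$ is a c.p.c.\ order zero map
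\[D_j\to\ell^\infty(\mathbb{N},A)/c_0(\mathbb{N},A)\subset\ell^\infty(\mathbb{N},\tilde A)/c_0(\mathbb{N},\tilde A).\]
Such maps on finite-dimensional algebras lift through quotients, because cones over finite-dimensional algebras are projective \cite{Lor}. Hence there are c.p.c.\ order zero maps $\phi_{j,m}:D_j\to A$ with $\|\phi_{j,m}(c)-(1-f_m)c\|\to0$. For large $m$ and all $a\in F$, we obtain
\[\bigl\|a-f_m^{1/2}af_m^{1/2}-\phi_{0,m}\psi_0(a)-\phi_{1,m}\psi_1(a)\bigr\|<2\varepsilon.\]

The elements $f_m^{1/2}af_m^{1/2}$ lie in $B_m$, where they can be approximated within $\varepsilon$ using $d+1$ order zero maps. Extend the accompanying c.p.c.\ maps from $B_m$ to $A$ by Arveson's theorem, and precompose them with $a\mapsto f_m^{1/2}af_m^{1/2}$. We have then approximated $F$ within $3\varepsilon$ using $d+3$ order zero maps.
\end{proof}

\begin{cor}
Let a countably infinite group $\Gamma$ act freely, minimally, and amenably on a finite-dimensional compact metrizable space $X$. Then $C(X)\rtimes_r\Gamma$ is classifiable: it is unital, simple, separable, nuclear, and $\mathcal{Z}$-stable, and it satisfies the UCT. If $\Gamma$ is not amenable, then it is a Kirchberg algebra.
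\end{cor}

\begin{proof}
The algebra is simple because the action is free and minimal, and it satisfies the UCT because the action is amenable \cite{Tu}. It has finite nuclear dimension by Theorem \ref{crossed}. A unital, simple, separable, infinite-dimensional algebra of finite nuclear dimension is $\mathcal{Z}$-stable \cite{Win12}, and it is purely infinite if it has no trace \cite[Section 5]{WZ}. An amenable action of a non-amenable group has no invariant probability measure, so in that case the crossed product has no trace.
\end{proof}

\section{Remarks on Controlled Mayer-Vietoris Pairs}

We close by comparing Theorem \ref{decomp} with the three requirements on a controlled Mayer-Vietoris pair in \cite[Section 5]{Chung}. The first is a decomposition with norm control on matrices of all sizes. Here it is given by the complete contractions $a\mapsto ha$ and $a\mapsto(1-h)a$. The second is that each subalgebra contain a neighborhood of its piece. This holds up to an arbitrarily small error: if the theorem is applied to the set of products of three elements of $F$, then for $a,b,c\in F$ the elements $b(ha)c$ and $b((1-h)a)c$ are close to $A_\PP$ and $u^*A_\PP u$ respectively. In the terminology of Jaime and Willett \cite{JW}, the algebra $A$ has weak complexity rank at most one.

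The third requirement concerns the intersection of the two subalgebras. Nuclear dimension does not need it, and Theorem \ref{decomp} does not provide it. Its analog in this setting would be a finite-dimensional algebra that approximately contains $h(1-h)F$ and is approximately contained in both pieces. This is the condition of having complexity rank at most one, and a Mayer-Vietoris argument shows that it forces $K_1$ to be torsion-free \cite{JW}.

That condition can fail for our algebras. Matui \cite{Mat} constructed free minimal Cantor $\Z^2$-systems with torsion in their coinvariants, and hence in $K_0$. By the K\"unneth formula, the product of such a system with a minimal Cantor $\Z$-system is a free minimal Cantor $\Z^3$-system with torsion in $K_1$. Thus two locally finite-dimensional almost ideals always suffice, but in general their overlap cannot be taken to be locally finite-dimensional as well.

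\end{document}
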